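\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\varepsilon}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Energy transfer in cubic NLS on the circle]{On the transfer of energy to high modes in cubic Schr\"odinger equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

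\begin{abstract}
Let $a$ be a smooth real function on the circle and let $s>1$. We show that, as soon as $a$ is not constant, the equation
$$i\psi_t=-\psi_{xx}+a(x)|\psi|^2\psi,\qquad x\in S^1,$$
has solutions whose $H^s$ norm starts arbitrarily small, becomes arbitrarily large, and repeats this beating any prescribed number of times. Hence the integrable equations are the only ones in this family for which the origin is stable in a Sobolev space above $H^1$. The case $a=\pm2\cos 2x$ is the equation of Gr\'ebert and Villegas-Blas. The transfer is an Arnold diffusion: a chaotic motion of nine low modes is used to steer a chain of six-wave resonances among high modes.
\end{abstract}

\maketitle

\section{Introduction}

Let $a$ be a smooth real valued function on $S^1=\R/2\pi\Z$. This paper is about the cubic Schr\"odinger equation
\begin{equation}\label{nls}
i\psi_t=-\psi_{xx}+a(x)|\psi|^2\psi,\qquad x\in S^1,\ t\in\R .
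\end{equation}
Mass and energy are conserved, so the flow is global on $H^s$ for $s\ge1$ and small solutions stay small in $H^1$. We ask whether they also stay small in $H^s$ for $s>1$, or whether energy can move to high Fourier modes (see \cite{Bou00}).

For constant $a$ the equation is integrable, and its conservation laws control all integer Sobolev norms. If a non-resonant potential is added to \eqref{nls}, small smooth solutions exchange almost no energy between distant modes for long times \cite{BG06}. Without a potential the linear part is totally resonant. Gr\'ebert and Villegas-Blas \cite{GV11} discovered that, for $a=\pm2\cos2x$, this produces a periodic beating between the modes $1$ and $-1$. Beatings were then found for the quintic equation \cite{GTh12,HP17} and for cubic systems \cite{GPT13}.

Large growth of Sobolev norms is known on the two-dimensional torus. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT10} constructed solutions going from an arbitrarily small to an arbitrarily large $H^s$ norm, Guardia and Kaloshin \cite{GK15} estimated the time needed, and Chen \cite{Che26} recently obtained unbounded orbits. These works rely on resonant rectangles, which do not exist in dimension one. On the circle, the closest result is due to Giuliani \cite{Giu21}. He obtains a prescribed growth for suitable $x$-dependent cubic nonlinearities, after adding a linear potential chosen for this purpose. To our knowledge, it was not known whether the origin is unstable for any fixed equation \eqref{nls}. We prove that it always is, unless the equation is integrable.

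\begin{theorem}\label{main}
Let $a\in C^\infty(S^1,\R)$ be non-constant. Let $s>1$, $0<\delta<K$ and $q\in\mathbb N$. There are a solution $\psi$ of \eqref{nls}, whose initial datum is a trigonometric polynomial, and times $0=T_0<T_1<\dots<T_{2q}$ such that
\begin{equation}\label{growth}
\|\psi(T_i)\|_{H^s}<\delta\quad\text{for even }i,\qquad
\|\psi(T_i)\|_{H^s}>K\quad\text{for odd }i .
\end{equation}
If $q$ and $K/\delta$ are fixed and $\delta$ is small enough, one can take $T_{2q}\le\delta^{-8s-12}$.
\end{theorem}

For constant $a$ the origin is stable in $H^2$, so we obtain a characterization of integrability.

\begin{corollary}
The origin is Lyapunov stable for \eqref{nls} in $H^s$ for some $s>1$ if and only if $a$ is constant.
\end{corollary}

To move energy between distant modes of size $L$ we use six-wave resonances. Their coefficients vanish in the integrable case, and they are only of order $L^{-4}$ in general. The nonlinear frequency shifts are much larger, so each resonance is detuned before it can exchange a significant amount of energy. When $\int a\ne0$, the leading normal form is even a definite function of the actions at fixed mass. There is then no fast diffusion channel as in \cite{Giu21}.

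We therefore make no attempt to keep the high modes in resonance. Nine low modes, which we call the \emph{engine}, are tuned so that their dynamics has a transverse homoclinic orbit. Each excursion along this orbit gives a small kick to a chain of high modes. The waiting time before each excursion can be chosen freely, and we choose it so that the kicks add up.

This is a form of the mechanism of Arnold \cite{Arn64}. Driving slow variables through the symbolic dynamics of a horseshoe is an idea from finite dimension, see \cite{Moe02,GTu17}. Horseshoes in normal forms of PDEs were constructed by Giuliani, Guardia, Martin and Pasquali \cite{GGMP21}, who suggested that they might lead to growth of Sobolev norms. Generic choices of modes are used in \cite{CKSTT10,PP12}, and frequency shifts are compensated by auxiliary modes in \cite{Che26}.

In Section 2 we choose a finite set of modes and compute the normal form on it. Section 3 studies the resulting dynamics and proves Theorem \ref{main}. Section 4 contains some comments.

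\section{The normal form}

Write $\psi=\sum\xi_je^{ijx}$, $a=\sum a_ke^{ikx}$, $I_j=|\xi_j|^2$ and $M=\sum I_j$. Equation \eqref{nls} becomes $i\dot\xi_j=\partial H/\partial\bar\xi_j$, where $H=H_0+P$ and
$$
H_0=\sum_j j^2I_j,\qquad P=\frac12\sum a_{l_1+l_2-j_1-j_2}\,\xi_{j_1}\xi_{j_2}\bar\xi_{l_1}\bar\xi_{l_2}.
$$
Let $(e_j)$ be the standard basis vectors. A monomial $\xi_{j_1}\cdots\xi_{j_m}\bar\xi_{l_1}\cdots\bar\xi_{l_m}$ has \emph{exponent}, \emph{momentum} and \emph{divisor}
$$
n=\sum_i(e_{j_i}-e_{l_i}),\qquad \Mc=\sum_i(j_i-l_i),\qquad \Omega=\sum_i(j_i^2-l_i^2).
$$
We denote by $\xi^n$ the monomial of lowest degree with exponent $n$. Set
$$
\sigma_0=\sum_k|a_k|^2,\quad \sigma_1=\sum_{k\ne0}|a_k|^2>0,\quad
\e_0=\frac{\delta^2}{50K^2},\quad \gamma=\frac{\min(s-1,1)}{30}.
$$
The order $r$ of the normal form is a large integer depending only on $s$. It is fixed in Lemma \ref{ext}.

\subsection{Resonant sextuples}
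A \emph{sextuple} is a pair of real triples $(j_1,j_2,j_3;l_1,l_2,l_3)$ with equal sums and equal sums of squares.

\begin{lemma}\label{ident}
Suppose that the two triples of a sextuple are not permutations of each other. For $1\le f,g\le3$ put
$$n_{fg}=j_1+j_2+j_3-j_f-l_g,\qquad D_{fg}=2\prod_{m\ne f}(j_m-l_g).$$
Then $\Delta=\prod_m(j_m-l_g)$ is nonzero and independent of $g$, and
\begin{equation}\label{sums}
\sum_{f,g}\frac1{D_{fg}}=0,\qquad
\sum_{f,g}\Big(\frac{4n_{fg}^2}{D_{fg}^3}-\frac1{D_{fg}^2}\Big)=\frac{3(j_1j_2+j_1j_3+j_2j_3)}{2\Delta^2}.
\end{equation}
\end{lemma}

\begin{proof}
The polynomials $\prod(t-j_m)$ and $\prod(t-l_m)$ differ by a nonzero constant, which proves the claim about $\Delta$. With $u=j_f-l_g$ we have $1/D_{fg}=u/2\Delta$, and the first identity follows.

Let $\bar\jmath$ be the common mean of the triples, $p_2=\sum(j_m-\bar\jmath)^2$ and $w=j_f+l_g-2\bar\jmath$, so that $n_{fg}=\bar\jmath-w$. By Newton's formulas, the power sums of degrees $3,4,5$ of the two centered triples differ by $3\Delta$, $0$ and $\frac52p_2\Delta$. Summing over $f,g$ gives
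$$\sum u^2=6p_2,\quad \sum u^3=9\Delta,\quad \sum u^3w=0,\quad \sum u^3w^2=\tfrac32p_2\Delta .$$
The second sum in \eqref{sums} is therefore $3(6\bar\jmath^{\,2}-p_2)/4\Delta^2$, which is the stated value.
\end{proof}

\subsection{Choice of the modes}
We build a finite list of real numbers $(\alpha_j)$ by repeating two operations.
\begin{itemize}
\item[(F)] Add a free parameter to the list.
\item[(S)] Take two entries $b,b'$ of the list, possibly the same one, and two free parameters $\alpha_2,\alpha_3$. Add $\alpha_2$, $\alpha_3$ and
$$
\alpha_1=\alpha_2+\alpha_3-b+D,\quad \alpha_4=b'+D,\quad\text{where}\quad D=\frac{(\alpha_2-b)(\alpha_3-b)}{b+b'-\alpha_2-\alpha_3}.
$$
\end{itemize}
In (S), $(b,b',\alpha_1;\alpha_2,\alpha_3,\alpha_4)$ is a sextuple, and the formulas parametrize a dense subset of the quadric of all sextuples starting with $b,b'$. We attach to this operation the vector $e_b+e_{b'}+e_{\alpha_1}-e_{\alpha_2}-e_{\alpha_3}-e_{\alpha_4}$. Let $\Rc$ be the lattice generated by these vectors.

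For an integer vector $n$ indexed by the list, put
$$\lambda=\sum n_j,\qquad A_n=\sum n_j\alpha_j,\qquad B_n=\sum n_j\alpha_j^2 .$$
These depend only on $n$ modulo $\Rc$. We call $n$ \emph{trivial} if it is congruent modulo $\Rc$ to a sum of $\lambda$ basis vectors.

\begin{lemma}\label{alg}
If $\lambda\in\{0,1,2\}$ and $\lambda B_n\ge A_n^2$ for all real values of the parameters, then $n$ is trivial.
\end{lemma}

\begin{proof}
We use induction on the number of operations. Suppose that the last one is (S), and let $n_1,\dots,n_4$ be the components of $n$ on the new entries. Modulo $\Rc$ we may assume that $\min(n_2,n_3,n_4)=0$.

The inequality holds on the whole quadric. This quadric contains the three lines on which $\alpha_1=\alpha_i=t$ and the other two new entries are $b,b'$. Letting $t\to\infty$ gives $0\le n_1+n_i\le\lambda$ for $i=2,3,4$. In particular $0\le n_1\le2$. By symmetry assume that $n_4=0$, and put $n_{23}=n_2+n_3$ and $\nu=n_1+n_{23}$. On the curve $\alpha_2=\alpha_3=t$ we have $\alpha_1\sim3t/2$, so
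$$\lambda(9n_1+4n_{23})\ge(3n_1+2n_{23})^2=\nu(9n_1+4n_{23})-n_1n_{23}.$$
This forces $\nu\le\lambda$.

Thus the new part of $n$ is a sum of $\nu\le2$ basis vectors. The corresponding entries can all be given the same value $t$, on one of the lines or on the curve. Let $n'$ be the old part of $n$ and $\lambda'=\lambda-\nu$. Then
$$\lambda(B_{n'}+\nu t^2)\ge(A_{n'}+\nu t)^2\qquad\text{for all }t\in\R .$$
If $\lambda'>0$, take $t=A_{n'}/\lambda'$. If $\lambda'=0$, the inequality forces $A_{n'}=0$. In both cases $\lambda'B_{n'}\ge A_{n'}^2$, so $n'$ is trivial, and so is $n$.

For (F), letting the new entry tend to infinity shows that its component $\nu$ lies in $[0,\lambda]$. We conclude in the same way.
\end{proof}

Our list consists of three groups.
\begin{itemize}
\item \emph{The engine} $x_0,\dots,x_8$. The entry $x_0$ is free. Two operations (S) give the sextuples $(x_0,x_0,x_1;x_2,x_3,x_4)$ and $(x_2,x_2,x_5;x_6,x_7,x_8)$, with vectors $\ell'$ and $\ell''$.
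\item \emph{The tuning entries} $x_0',\dots,x_8'$ and $x_*$, all free.
\item \emph{The high entries}, of the form $x_0+c$. We start with a free $c_0$. For $1\le i\le d$, an operation (S) gives the translate by $x_0$ of a sextuple $(0,c_{i-1},c_{i,1};c_{i,2},c_{i,3},c_i)$, with vector $\ell_i$.
\end{itemize}
Each of these sextuples has at least three entries that belong to no other. Hence every nonzero element of $\Rc$ has $\ell^1$ norm at least $6$. We impose three open conditions.
\begin{itemize}
\item[(a)] The $x$'s are positive and distinct. The system
\begin{equation}\label{tune}
G_i(X):=\frac{\sigma_1}{x_i^2}-\frac{\sigma_0}2\Big(\frac{X_*^2}{(x_i-x_*)^2}+\sum_{l=0}^8\frac{X_l^2}{(x_i-x_l')^2}\Big)=0,\qquad 0\le i\le8,
\end{equation}
where $X_*=1-\sum X_l$, has a nondegenerate solution with all $X_l>0$ and $X_*>0$.
\item[(b)] The $c$'s are positive, $d\ge2$, and $c_0^{2s}+\sum_{i,m}c_{i,m}^{2s}<\e_0c_d^{2s}$.
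\item[(c)] The numbers $\kappa_i=c_{i-1}^{-2}+c_{i,1}^{-2}-c_{i,2}^{-2}-c_{i,3}^{-2}-c_i^{-2}$ are distinct.
\end{itemize}

These conditions can be met. For (a), take the sextuples $(20,20,27;23,26,18)$ and $(23,23,93;53,83,3)$. Put $x_l'=x_l+\theta$, $x_*=1/\theta$ and $X_l=\theta Y_l$. As $\theta\to0$ the system becomes $\sigma_0Y_i^2=2\sigma_1x_i^{-2}$, and the implicit function theorem applies.

For (b), take $c_{i,2}=c_{i,3}=\theta c_{i-1}$ with $\theta\le1/3$. Then $c_i\ge(1+\theta^2)c_{i-1}$ and $c_{i,1}\le3\theta c_{i-1}$. The left side of (b) is at most
$$\big((1+\theta^2)^{-2sd}+3^{2s+1}\theta^{2s-2}\big)c_d^{2s}.$$
Since $s>1$, it suffices to take $\theta$ small and then $d$ large.

Condition (c) holds on a dense set. Indeed $\kappa_i$ has a pole at $c_{i,2}=0$, while $\kappa_{i'}$ does not depend on $c_{i,2}$ for $i'<i$.

We now use Hilbert's irreducibility theorem in the following form \cite[Ch.~3]{Ser08}. If finitely many elements of $\Q(t_1,\dots,t_m)$ are not squares, then the rational points where none of them takes a square value are dense in $\R^m$. By Lemma \ref{alg} this applies to $\lambda B_n-A_n^2$ for nontrivial $n$. After clearing denominators we obtain a list of integers satisfying (a), (b), (c) and
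\begin{itemize}
\item[(d)] $\lambda B_n-A_n^2$ is not a square, for every nontrivial $n$ with $\lambda\in\{0,1,2\}$ and $|n|_1\le2r$.
\end{itemize}
In particular its entries are distinct. \emph{This list is now fixed.}

Given integers $1\ll N\ll L$, let $\Lambda\subset\Z$ consist of the \emph{low modes} $xN$, for $x$ in the first two groups, and the \emph{high modes} $x_0N+cL$. We label these modes by $x$ and $c$. The vectors of $\Rc$ have zero momentum and zero divisor.

\begin{lemma}\label{closed}
For every large $Y$ there are integers $L\in[Y,2Y]$ and $N\in[Y^\gamma,2Y^\gamma]$ with the following property. Put $k_0=Y^{\gamma/4}$. Consider a monomial of degree at most $2r$, with $\Omega=0$, $|\Mc|\le rk_0$, and at most two indices outside $\Lambda$. Then either all its indices lie in $\Lambda$ and its exponent belongs to $\Rc$, or it has exactly two outside indices, one on a factor $\xi$ and one on a factor $\bar\xi$.
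\end{lemma}

\begin{proof}
If the second alternative fails, we may assume that the $\lambda\le2$ outside indices are all on factors $\bar\xi$. Let $n$ be the exponent of the other factors, and compute $A_n,B_n$ with the modes of $\Lambda$. The outside indices have sum $A_n-\Mc$ and sum of squares $B_n$. Hence
$$F(N,L)=\lambda B_n-(A_n-\Mc)^2$$
is the square of an integer. If $\Mc=0$ and $n$ is trivial, the outside indices would lie in $\Lambda$. So $\lambda=0$ in that case, and the first alternative holds.

In all other cases $F$ is not a square in $\Q[N,L]$. If $\Mc\ne0$, this is because $F(0,0)<0$. If $\Mc=0$, it follows from (d) by evaluating at $(1,1)$. There are $O(k_0)$ such polynomials. It is enough to show that each takes square values on a proportion $O(Y^{-\gamma/3})$ of the pairs $(N,L)$.

Let $f\in\Z[t]$ have degree at most $2$, be $O(U^2)$ on $[U,2U]$, and not be a square in $\Q[t]$. Then $f(t)$ is a square for $O(U^{2/3})$ integers $t\in[U,2U]$. Indeed, if the discriminant of $f$ vanishes there is at most one such $t$. Otherwise $y^2=f(t)$ is a nondegenerate conic, and we use Jarn\'\i k's theorem \cite{Jar26}: a strictly convex arc of length $O(U)$ contains $O(U^{2/3})$ integer points.

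If $F$ does not depend on $L$, apply this in the variable $N$. Otherwise $F(N,\cdot)$ is a square in $\Q[L]$ for at most two values of $N$, as one sees from its discriminant. For the other values of $N$, apply the bound in the variable $L$.
\end{proof}

From now on $N,L$ are given by Lemma \ref{closed}. The symbols $o(\cdot)$ and $\ll$ refer to $L\to\infty$.

\subsection{Normal form on the chosen modes}
Let $\Ac$ be the space with norm $\|\xi\|=\sum(1+|j|/L)^{s+2}|\xi_j|$. We write $\xi=\xi_\Lambda+v$, with $v$ supported outside $\Lambda$.

\begin{proposition}\label{NF}
There is a canonical map $\tau$, defined on a ball of $\Ac$ of radius independent of $L$, such that $\|\tau(\xi)-\xi\|\le C\|\xi\|^3$ and
$$H\circ\tau=H_0+Z+R,$$
where:
\begin{itemize}
\item[(i)] $Z$ is a real polynomial of degree at most $2r$, whose monomials have $\Omega=0$ and $|\Mc|\le rk_0$. Its coefficients, and its vector field on bounded sets of $\Ac$ and of $\ell^1$, are bounded uniformly in $L$. For $\|\xi\|\le L^{-1/2}$, the vector field of $R$ is $O(L^{-r})$ in $\Ac$ and has Lipschitz constant $O(L^{-r})$ in $\ell^1$.
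\item[(ii)] $Z=Z(\xi_\Lambda)+\langle\Gamma(\xi_\Lambda)v,v\rangle+O(\|v\|^3)$ with $\Gamma$ Hermitian. The monomials of $Z(\xi_\Lambda)$ have exponents in $\Rc$.
\item[(iii)] The part of $Z(\xi_\Lambda)$ with exponent $0$ is $h(I)=h_4+h_6+O(|I|^4)$, where
\begin{equation}\label{h}
h_4=a_0\Big(M^2-\frac12\sum_jI_j^2\Big),\qquad
h_6=\sum_j\gamma_jI_j(2M-I_j)^2-\frac{\sigma_0}2\sum_{j\ne m}\frac{I_j^2I_m}{(j-m)^2}+\tilde h_6 .
\end{equation}
Here $\gamma_j=(\sigma_1+o(1))/4j^2$. The coefficients of the cubic polynomial $\tilde h_6$ are $o(N^{-2})$, and they are $o(L^{-2})$ for the monomials that contain a high action.
\item[(iv)] The coefficients of $\xi^{\ell'}$ and $\xi^{\ell''}$, multiplied by $N^4$, have nonzero real limits. So do the coefficients of the $\xi^{\ell_i}$, multiplied by $L^4$.
\item[(v)] A monomial of $Z(\xi_\Lambda)$ whose exponent is not in $\Z\ell'+\Z\ell''$ has coefficient $O(NL^{-3})$.
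\end{itemize}
\end{proposition}

\begin{proof}
\emph{The procedure.} Since $a$ is smooth, the terms of $P$ with $|\Mc|>k_0$ have a vector field smaller than any power of $L^{-1}$. We put them in $R$ and keep the name $P$ for the rest.

For a homogeneous polynomial $Q$, let $|Q|$ be the sum over $k$ of the supremum of its coefficients of momentum $k$. Then $|P|\le C$ and $|\{Q,Q'\}|\le C|Q||Q'|$. Moreover, each coefficient of $\{Q,Q'\}$ is at most $C|Q|$ times the largest coefficient of $Q'$ that contributes to it. If $Q$ has momenta at most $rk_0$, Young's inequality bounds its vector field on $\Ac$ and on $\ell^1$ in terms of $|Q|$.

The part $Q_\Omega$ with divisor $\Omega\ne0$ is removed by the time one flow of $iQ_\Omega/\Omega$. As $|\Omega|\ge1$, the usual Birkhoff procedure gives (i); see \cite[Section 2]{GV11}. Lemma \ref{closed} then gives (ii). We perform the steps in a particular order. Write $P=P^\sharp+P^\flat$, where $P^\sharp$ collects the terms with $|\Omega|\ge L^2/2$. We first remove $P^\sharp$ alone, with a generator $\chi$ satisfying $|\chi|=O(L^{-2})$. Then we remove the other nonresonant terms, degree by degree.

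\smallskip
\emph{Proof of (v).} Call a monomial \emph{tame} if each of its indices has the form $j=c(j)L+O(N)$ with $c(j)$ a bounded integer. The implicit constants will be enlarged finitely many times. In a bracket, the contracted index is determined up to $O(k_0)$ by the other indices of either factor. So tame monomials come only from tame monomials.

A tame monomial satisfies $\sum(c(j_i)-c(l_i))=0$ and
$$\Omega=L^2\Omega_0+O(NL),\qquad \Omega_0=\sum\big(c(j_i)^2-c(l_i)^2\big).$$
Call it \emph{balanced} if the lists $(c(j_i))$ and $(c(l_i))$ are permutations of each other. We claim that, after the first step, all the terms of the Hamiltonian have the following property.
\begin{itemize}
\item[$(*)$] Tame unbalanced monomials have coefficients $O(L^{-2})$, and $O(NL^{-3})$ if $\Omega_0=0$.
\end{itemize}
The first step gives
$$H_0+P^\flat+\{P^\flat,\chi\}+\tfrac12\{P^\sharp,\chi\}$$
and terms of higher degree with coefficients $O(L^{-4})$. Tame monomials of $P^\flat$ have $\Omega_0=0$, so they are balanced, being of degree four. Those of $\{P^\flat,\chi\}$ have $\Omega_0\ne0$.

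Consider a tame unbalanced monomial of $\{P^\sharp,\chi\}$ with $\Omega_0=0$. Its $c$'s form a sextuple as in Lemma \ref{ident}. The nine contractions that can produce it have divisors $\pm L^2D_{fg}+O(NL)$, so they all come from $P^\sharp$. Its coefficient is a fixed multiple of a sum
$$\sum_{k+k'=-\Mc}a_ka_{k'}\Big(L^{-2}\sum_{f,g}D_{fg}^{-1}+O(NL^{-3})\Big),$$
which is $O(NL^{-3})$ by \eqref{sums}. So $(*)$ holds after the first step.

At each later step, $(*)$ shows that the tame unbalanced monomials of the generator have coefficients $O(NL^{-3})$. Bracketing with a balanced monomial changes neither $\Omega_0$ nor the property of being balanced. Hence $(*)$ persists. The monomials in (v) are tame and unbalanced, with $\Omega_0=0$, which proves (v).

\smallskip
\emph{Proof of (iv).} The quartic part of $Z$ is the resonant part of $P$. Since $\{P^\flat,\chi\}$ has no resonant term, the sextic part of $Z$ is
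\begin{equation}\label{Z6}
\frac12\sum_{\Omega\ne0}\Big\{P_{-\Omega},\frac{iP_\Omega}\Omega\Big\}
=\sum_{\Omega\ne0}\sum_{n\in\Z}\frac1\Omega\Big|\frac{\partial P_\Omega}{\partial\bar\xi_n}\Big|^2 .
\end{equation}
For one of our sextuples of modes, the coefficient is thus a fixed nonzero real multiple of
$$\sum_{|k|\le k_0}|a_k|^2\sum_{f,g}\frac1{D_{fg}+2kn_{fg}+k^2}.$$
Expand in $k$. Odd powers cancel because $|a_k|=|a_{-k}|$. By \eqref{sums}, the sum equals
$$\Big(\sum_{|k|\le k_0}k^2|a_k|^2\Big)\frac{3(j_1j_2+j_1j_3+j_2j_3)}{2\Delta^2}$$
up to $O(N^{-6})$ for $\ell',\ell''$, and up to $O(L^{-6})$ for $\ell_i$. The first factor has a positive limit because $a$ is not constant. By (a) and (b), the second is asymptotic to a positive multiple of $N^{-4}$, respectively $L^{-4}$.

\smallskip
\emph{Proof of (iii).} The formula for $h_4$ follows from (ii), since $\Rc$ has no nonzero vector of norm at most $4$. In \eqref{Z6} we group the monomials of $\partial P/\partial\bar\xi_n$ by exponent.

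The exponent $e_j$ gives the term $a_k\xi_j(2M-I_j)$ with $n=j+k$. This yields the first sum in $h_6$, with $\gamma_j=\sum_{0<|k|\le k_0}|a_k|^2/(4j^2-k^2)$. The exponent $2e_j-e_m$ has $-\Omega=2(j-m)^2(1+o(1))$ and yields the second sum.

For three distinct modes $j,l,m$, the coefficient of $I_jI_lI_m$ coming from the remaining exponents is
$$-4\sum_{|k|\le k_0}|a_k|^2\Big(\frac1{D_j(k)}+\frac1{D_l(k)}+\frac1{D_m(k)}\Big),$$
where $D_m(k)=2(j-m)(l-m)+2k(j+l-m)+k^2$, and $D_j,D_l$ are obtained by permuting the modes. The bracket vanishes at $k=0$, and each $D$ varies by a relative amount $o(1)$. The coefficient is therefore $o(N^{-2})$, and it is $o(L^{-2})$ if at least two of the modes are high. If only $j$ is high, we use
$$D_m(k)+D_l(-k)=2(l-m+k)^2,\qquad D_m(k)\sim-D_l(-k)\sim2j(l-m+k).$$
This gives $1/D_m(k)+1/D_l(-k)\sim-1/2j^2$, which cancels $1/D_j(k)\sim1/2j^2$ up to $o(L^{-2})$.
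\end{proof}

\section{Dynamical consequences}

\subsection{The reduced system}
The high modes will carry actions of size $\rho$, where
\begin{equation}\label{rho}
L^{-2s-3/2}\le\rho\le L^{-2s}\log L .
\end{equation}
All estimates are uniform in this range. The other scales are
$$
\begin{array}{lllll}
a_0\ne0:& p=N^{5/2}\rho^{1/2},& S=Np,& \beta=1,& \varpi_0=\rho,\\[2pt]
a_0=0:& p=N^4\rho,& S=Np,& \beta=SN^{-2},& \varpi_0=S^2L^{-2},
\end{array}
$$
together with $\eta=N\rho$ and $p'=(\e^2\eta^2p)^{1/3}$. The constant $\e>0$ is chosen in Lemma \ref{hom}. With our value of $\gamma$ we have
\begin{equation}\label{scales}
\begin{gathered}
\beta\eta=N^{-4}p^2,\qquad \rho\ll\eta\ll p'\ll p\ll S\ll N^{-4}L^{-1},\\
S^3\ll\varpi_0\ll\beta\eta,\qquad S^3\ll\rho,\qquad SN^{2s}\ll\rho L^{2s}.
\end{gathered}
\end{equation}
If $a_0\ne0$ we also have $S^2L^{-2}\ll\varpi_0$. Put
$$\varpi=\frac{\varpi_0}{\beta\eta},\qquad \mu=\frac{L^{-4}\eta^{1/2}\rho^{3/2}}{\beta\eta},\qquad\text{so that}\quad \mu\ll\varpi\ll1 .$$

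We now define base actions $I^*$. On the engine they are
$$(I^*_{x_0},\dots,I^*_{x_8})=(0,\,3p,\,p,\,p,\,p,\,2p',\,2p,\,p',\,p'),$$
so that $\ell'\cdot I^*=\ell''\cdot I^*=0$. On the tuning modes they are $SX_0,\dots,SX_8,SX_*$, with $X$ near the solution of \eqref{tune}. For the high modes, fix $\e_1\in(0,1)$ with $\e_1\sum_ic_i^{2s}\le\e_0c_d^{2s}$ and put
$$
I^*_{c_i}=\e_1\rho\ \ (i<d),\qquad I^*_{c_d}=(1+\e_1)\rho,\qquad I^*_{c_{i,1}}=o_i\rho,\qquad I^*_{c_{i,2}}=I^*_{c_{i,3}}=2\rho,
$$
where $o_1=3$, $o_d=6$, and $o_i=1+i/d$ otherwise.

Write $\xi_j=\sqrt{I_j}\,e^{-i\theta_j}$. The flow of $H_0+Z(\xi_\Lambda)$ preserves the set of actions
\begin{equation}\label{act}
I=I^*+\tfrac12\eta|\zeta|^2\ell'+\eta J\ell''+\rho\sum_{i=1}^dy_i\big(\ell_i-\tfrac12\ell'\big).
\end{equation}
The conjugate angles are given by
$$\zeta=|\zeta|e^{-i\ell'\cdot\theta/2},\qquad \varphi=\ell''\cdot\theta,\qquad \phi_i=\big(\ell_i-\tfrac12\ell'\big)\cdot\theta .$$
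The variable $\zeta$ equals $\eta^{-1/2}\xi_{x_0}$ times a phase depending on the other modes, so it is smooth at $\xi_{x_0}=0$.

Let $\one=(1,\dots,1)$. We let $y$ vary in the tube of radius $3\e_2$ around the segment $[0,\one]$, where $3\e_2\le\e_1/4$. All high actions are then comparable to $\rho$. At $y=t\one$, up to a term independent of $i$, the number $\ell_i\cdot I/\rho$ equals $3+t$ for $i=1$, $5+t$ for $i=d$, and $1+i/d$ otherwise. We fix $\e_2$ so small that these $d$ quantities remain distinct on the closed tube.

We use the slow time $\tilde t=\beta\eta t$, and a dot now denotes $d/d\tilde t$. The variables $(\zeta,J,\varphi)$ follow the Hamiltonian $\Hc_L=(Z-h(I^*))/\beta\eta^2$, with $i\dot\zeta=\partial_{\bar\zeta}\Hc_L$, $\dot\varphi=\partial_J\Hc_L$ and $\dot J=-\partial_\varphi\Hc_L$.

\begin{lemma}\label{red}
Given real numbers $\omega$ and $\omega_0$, one can choose $X$ so that the following holds, for bounded $(\zeta,J)$ and $y$ in the tube. The Hamiltonian $\Hc_L$ converges in $C^2$ to
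\begin{equation}\label{Hlim}
\Hc=\frac b2|\zeta|^4+b'|\zeta|^2J+\frac{b''}2J^2+\omega J+g\Re\zeta^2+\e g'\cos\varphi ,
\end{equation}
and
\begin{align}
\dot y_i&=\mu\big(g_i(y)\Im(\zeta e^{-i\phi_i})+o(1)\big),\label{ydot}\\
\dot\phi_i&=\omega_0+f|\zeta|^2+f'J+o(1),\label{phidot}\\
\dot\phi_i-\dot\phi_{i'}&=\varpi\big(w_i(y)-w_{i'}(y)+o(1)\big).\label{diff}
\end{align}
The errors in \eqref{ydot} and \eqref{phidot} are $o(1)$ in $C^1$. The real constants $b,b',b'',f,f',g,g'$ do not depend on $\omega,\omega_0,\e$, and $bb'gg'\ne0$. The smooth functions $g_i$, and $w_i-w_{i'}$ for $i\ne i'$, do not vanish on the closed tube.
\end{lemma}

\begin{proof}
\emph{Terms with exponent $0$.} We only differentiate $h$ along vectors whose components sum to zero. So we may treat $M=S(1+o(1))$ as a constant in \eqref{h}. For a high mode $j$ this gives
\begin{equation}\label{highfreq}
\partial_jh=-a_0I_j+\frac1{j^2}\Big(\sigma_1M^2-\frac{\sigma_0}2\sum_mI_m^2\Big)+o(S^2L^{-2})+O(S^3).
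\end{equation}
For the engine we get, at $I^*$ and in the $C^1$ sense with respect to $X$,
$$(\partial_{x_i}-\partial_{c_0})(h-h_4)=S^2N^{-2}\big(G_i(X)+o(1)\big).$$
Since $\beta\eta\ll S^2N^{-2}$, condition (a) allows us to make these nine quantities equal to $\beta\eta\nu_i$, for any prescribed constants $\nu_i$. Choose $\nu_0=\omega_0$, $\ell'\cdot\nu=0$ and $\ell''\cdot\nu=\omega$. Using $\ell'\cdot I^*=\ell''\cdot I^*=0$ and \eqref{highfreq}, we obtain at $I^*$
$$\ell'\cdot\nabla h=0,\qquad \ell''\cdot\nabla h=\beta\eta\,\omega,\qquad \ell_i\cdot\nabla h=\beta\eta(\omega_0+o(1)).$$

On the engine and the high modes, \eqref{h} also gives $\partial_j\partial_lh=\beta(b_j\delta_{jl}+o(1))$. If $a_0\ne0$, then $b_j=-a_0$. If $a_0=0$, then $b_j=0$ for high modes, and
$$b_{x_i}=-\sigma_0\Big(\frac2{x_i^2}+\frac{X_*}{(x_i-x_*)^2}+\sum_l\frac{X_l}{(x_i-x_l')^2}\Big)<0,$$
evaluated at the solution of \eqref{tune}. Higher derivatives are negligible, because $|I-I^*|=O(\eta)$.

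Taylor's formula now gives the first four terms of \eqref{Hlim}, with $b=\frac14\sum b_j(\ell'_j)^2\ne0$ and $b'=-b_{x_2}\ne0$. It also gives the main terms of \eqref{phidot}. These do not depend on $i$, since all the $\ell_i$ have the same low part.

Finally \eqref{highfreq} gives the main term of \eqref{diff}. If $a_0\ne0$, then $w_i=-a_0\ell_i\cdot I/\rho$, where only the high modes are counted. If $a_0=0$, then $\sigma_1=\sigma_0$ and $w_i$ is a fixed positive multiple of $\kappa_i$. In both cases the $w_i$ are distinct.

\smallskip
\emph{Terms with exponent $t'\ell'+t''\ell''\ne0$.} We have
$$\xi^{\ell'}\sim\sqrt3\,\eta p^2\zeta^2,\qquad \xi^{\ell''}\sim2\e\eta p^2e^{-i\varphi}.$$
By Proposition \ref{NF}(iv) and \eqref{scales}, these monomials and their conjugates give the last two terms of \eqref{Hlim}.

Every other monomial of this kind is $O(S\eta p^2)=o(\beta\eta^2)$. If $|t'|+|t''|=1$, this is because it contains an extra action. Otherwise, the factors with indices different from $x_2$ already bound it by $C(\eta p^{3/2})^{|t'|}(\eta p)^{|t''|}\le C\eta^2p^2$. Differentiating in the rescaled variables does not worsen these bounds.

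These terms do not contribute to $\dot y_i$. Through the actions $I_{x_1},\dots,I_{x_4}$ they contribute $O(\eta/p)$ to $\dot\phi_i$, by the same amount for all $i$. Through extra high actions they contribute $O(\eta p^2/\beta\eta)=o(\varpi)$.

\smallskip
\emph{Terms whose exponent involves $\sum t_i\ell_i\ne0$.} The monomial $\xi^{\ell_i}$ equals $\eta^{1/2}\rho^{5/2}\zeta e^{-i\phi_i}$ times a positive function of $y$. By Proposition \ref{NF}(iv), it gives the main term of \eqref{ydot}.

If $\sum|t_i|=1$, a monomial contains five high factors and an odd number of factors with index $x_0$. Unless it is $\xi^{\pm\ell_i}$, it contains two more factors. If $\sum|t_i|\ge2$, it contains at least eight high factors: six with labels $c_{i,m}$ and two with labels $c_i$. By Proposition \ref{NF}(v), all these other terms are
$$O\big(NL^{-3}(S\eta^{1/2}\rho^{5/2}+\rho^4)\big)=o\big(L^{-4}\eta^{1/2}\rho^{5/2}\big).$$
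This proves \eqref{ydot}. The terms of this last group contribute $O(\mu)$ to $\dot\phi_i$ and $o(\mu)$ to $\Hc_L$.
\end{proof}

\subsection{A homoclinic orbit}
For $\e=0$ and $J=0$, the point $\zeta=0$ is a saddle of \eqref{Hlim}. It has a homoclinic orbit $\zeta^0(\tilde t)$, lying on the lemniscate $\frac b2|\zeta|^4+g\Re\zeta^2=0$. For every $\e$ the set $\{\zeta=0\}$ is invariant.

\begin{lemma}\label{hom}
One can choose $\omega,\omega_0$ and $\e>0$ so that the following holds on the level $\Hc=0$.
\begin{itemize}
\item[(i)] We have $\dot\varphi>0$ on a neighborhood of the loop and the saddle. The return map $F$ to $\varphi\in2\pi\Z$ has $\zeta=0$ as a hyperbolic fixed point, with a transverse homoclinic orbit $(z_k)_{k\in\Z}$ in this neighborhood.
\item[(ii)] Let $\phi$ solve $\dot\phi=\omega_0+f|\zeta|^2+f'J$. Its increment $\vartheta$ over one period of the orbit $\zeta=0$ is not in $\pi\Z$.
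\item[(iii)] Along the homoclinic orbit, $G=\int_\R\zeta e^{-i\phi}\,d\tilde t\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $U(t)=\int_0^t|\zeta^0|^2$. The integrals
$$\int_\R|\zeta^0|^2e^{i(\omega t+b'U)}\,dt\qquad\text{and}\qquad\int_\R\zeta^0e^{-i(\omega_0t+fU)}\,dt$$
are Fourier transforms of nonzero, exponentially decaying functions. So their zeros in $\omega$ and $\omega_0$ are isolated. Choose $\omega>|b'|\max|\zeta^0|^2$ and $0<\omega_0<\omega/2$ such that neither integral vanishes.

The function $\Hc(\zeta,J,\varphi)-\Hc(0,J,\varphi)$ vanishes to second order on $\zeta=0$, and its time derivative is $\e g'b'|\zeta|^2\sin\varphi$. The Melnikov function of the loop is therefore
$$\varphi_0\longmapsto g'b'\int_\R|\zeta^0|^2\sin(\varphi_0+\omega t+b'U)\,dt,$$
and it has simple zeros. By Melnikov's theorem for two degrees of freedom \cite{HM82}, simple zeros give a transverse homoclinic orbit in the energy level, for all small $\e>0$. This proves (i).

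As $\e\to0$, this orbit converges to a translate of $(\zeta^0,J=0)$, and $\zeta$ decays exponentially, uniformly in $\e$. Hence $|G|$ has a nonzero limit. Also $\vartheta\to2\pi\omega_0/\omega\in(0,\pi)$.
\end{proof}

We fix these constants. Since $\partial_J\Hc>0$ near the loop, we may replace $J$ by the coordinate $E=\Hc(\zeta,J,\varphi)$. Put $W=(\zeta,E,y,\phi)$, where $\phi=(\phi_1,\dots,\phi_d)$. Let $\Uc$ be the region where $\zeta$ is in the neighborhood of Lemma \ref{hom}, $|E|$ is small, and $y$ is in the tube. In $\Uc$ we can use $\varphi$ as the independent variable.

\subsection{The other modes}
The chaotic motion amplifies errors exponentially, so we cannot simply compare the equation with its truncation. We show instead that the neglected terms are small and depend weakly on the past of $W$.

Complete $(W,\varphi)$ into coordinates for $\xi_\Lambda$ as follows. Add to \eqref{act} a vector $\mathsf c$ in a fixed complement of the span of $\Rc$, with $\mathsf c_{x_0}=0$. Let $\Theta$ denote the angles conjugate to $\mathsf c$. We consider the solutions of the full Hamiltonian $H\circ\tau$ with initial values
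\begin{equation}\label{data}
v=0,\quad \mathsf c=0,\quad y=\one,\quad E=0,\quad \theta_j=0\ \ (j\ne x_0).
\end{equation}
They are parametrized by the initial value of $\zeta$.

\begin{lemma}\label{ext}
Let $r$ be large enough, depending only on $s$. As long as $W\in\Uc$ and $\tilde t\le\mu^{-1}\log L$, these solutions satisfy $\|v\|+|\mathsf c|\le\rho^2$ and $E=o(1)$. As a function of $\varphi$, $W$ solves the system of Lemma \ref{red} up to an error $\mathsf e=O(\mu^2)$. For two such solutions,
\begin{equation}\label{memory}
|\mathsf e(\varphi)-\mathsf e'(\varphi)|\le o(1)\sup_{[0,\varphi]}|W-W'| .
\end{equation}
\end{lemma}

\begin{proof}
We denote by $C_s$ various exponents that depend on $s$ but not on $r$. The physical time is at most $L^{4s+7}$. We argue by bootstrap, assuming $\|v\|+|\mathsf c|\le\rho^2$. Then $\|\xi\|=O(S^{1/2})\ll L^{-1/2}$.

By Proposition \ref{NF}, $\xi_\Lambda$ follows $H_0+Z(\xi_\Lambda)$ up to an error $\mathcal E(\xi)$, and
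$$i\partial_tv=\big(\operatorname{diag}(j^2)+\Gamma(\xi_\Lambda)\big)v+\mathcal E_1(\xi).$$
Both errors are $O(\|v\|^2+L^{-r})$, with Lipschitz constant $O(\|v\|+L^{-r})$ in $\ell^1$.

If $j\ne l$ and $\Gamma_{jl}\ne0$, then $j-l=O(L)$ and $j^2-l^2=O(L^2)$, so $j,l=O(L^2)$. The linear propagator is thus unitary on a block $|j|\le CL^2$, and diagonal and unitary outside it. Its norm on $\Ac$ and on $\ell^1$ is at most $L^{C_s}$. Duhamel's formula gives $\|v\|\le L^{C_s-r}$. For two solutions it also gives
\begin{equation}\label{lipv}
\|v(t)-v'(t)\|_{\ell^1}\le\sup_{[0,t]}|\xi_\Lambda-\xi'_\Lambda| .
\end{equation}

The change of coordinates and the truncated vector field have derivatives $O(L^{C_s})$. The truncated field preserves $\mathsf c$ and does not depend on $\Theta$. Hence $\mathsf c$ and $\mathsf e$ are $O(L^{C_s-r})$, which closes the bootstrap and gives $\mathsf e=O(\mu^2)$. It follows that $\Hc_L$ varies by $o(1)$, so $E=o(1)$.

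Now compare two solutions at equal values of $\varphi$. Let $D,D_1,D_2,D_3$ be the suprema over $[0,\varphi]$ of the differences of $W$, $\mathsf c$, $(\Theta,t)$ and $\mathcal E$, respectively. We have $\|\partial_t\xi\|_{\ell^1}\le L^{C_s}$, so passing from equal values of $\varphi$ to equal times costs at most $L^{C_s}D_2$. With \eqref{lipv} this gives
$$D_3\le L^{C_s-r}(D+D_1+D_2).$$
Integrating the equations for $\mathsf c$, $\Theta$ and $t$ gives
$$
D_1\le L^{C_s}D_3+L^{C_s-r}(D+D_1+D_2),\qquad
D_2\le L^{C_s}(D+D_1+D_3)+L^{C_s-r}D_2 .
$$
For large $r$ we conclude that $D_2\le L^{C_s}D$ and $D_1+D_3\le L^{C_s-r}D$. This implies \eqref{memory}.
\end{proof}

\subsection{Steering the high modes}

\begin{proposition}\label{steer}
Fix a finite sequence of points of the segment $[0,\one]$, starting at $\one$, with consecutive points at distance at most $\e_2$. For $L$ large, one of the solutions \eqref{data} stays in $\Uc$ while $y$ comes within $\e_2$ of each of these points, in the given order. This takes a slow time $O(1/\mu)$.
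\end{proposition}

\begin{proof}
We use a large integer $m$, chosen before $L$. The constants $c,C$ do not depend on $m$ or $L$.

Let $W^k$ be the value of $W$ at $\varphi=2\pi k$. Square brackets will denote the difference between two solutions. By Lemmas \ref{red} and \ref{ext} and Gronwall's inequality,
\begin{equation}\label{map}
W^{k+1}=\Pi(W^k)+o(1),\qquad [W^{k+1}]=[\Pi(W^k)]+o(1)\max_{l\le k}\big|[W^l]\big| .
\end{equation}
Here $\Pi(\zeta,E,y,\phi)=(F_E(\zeta),E,y,\phi+\Phi(\zeta,E)\one)$ is the smooth return map of the limit system, and $F_0=F$.

\smallskip
\emph{Step 1: any sequence of excursions can be followed.} The set $\{0\}\cup\{z_k\}$ is hyperbolic for $F$ \cite[Ch.~6]{KH95}. So there are $\lambda>1$ and bases of $\R^2$ at its points, converging to the basis at $0$ as $|k|\to\infty$, in which $DF$ is diagonal with entries of modulus at least $\lambda$ and at most $1/\lambda$.

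By Lemma \ref{hom}(ii), there is $l_0$ such that $0$ is interior to the convex hull of the points $e^{-il\vartheta}$, $0\le l\le l_0$. For such $l$, a \emph{pulse of type $l$} is the sequence
$$0,\ z_{-m-l+1},\ \dots,\ z_{m-1},\ 0 .$$
Any concatenation of pulses is a pseudo-orbit of $F$ with jumps $O(e^{-cm})$. Let $(\mathsf u^k,\mathsf s^k)$ be the unstable and stable coordinates of $\zeta^k$ relative to its $k$-th point.

Start with the interval $\mathcal I_0$ of data \eqref{data} such that $|\mathsf u^0|\le m^{-2}$ and $\mathsf s^0=0$. We construct nested compact intervals $\mathcal I_k$ with these properties: on $\mathcal I_k$ we have $|\mathsf s^k|\le m^{-2}$, the function $\mathsf u^k$ maps $\mathcal I_k$ onto $[-m^{-2},m^{-2}]$, and any two solutions from $\mathcal I_k$ satisfy
\begin{equation}\label{cone}
\begin{gathered}
|[\mathsf s^k]|\le|[\mathsf u^k]|,\qquad |[E^k]|+|[y^k]|\le\e_3|[\mathsf u^k]|,\qquad |[\phi^k]|\le C_3|[\mathsf u^k]|,\\
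|[\mathsf u^k]|\ge\sqrt\lambda\,|[\mathsf u^{k-1}]|\quad(k\ge1).
\end{gathered}
\end{equation}
Suppose this holds up to $k$. Then the maximum in \eqref{map} is $O(|[\mathsf u^k]|)$. The differences $[\mathsf u^{k+1}]$ and $[\mathsf s^{k+1}]$ are given by the diagonal matrix, up to an error $(C\e_3+\e(m)+o(1))|[\mathsf u^k]|$, where $\e(m)\to0$ as $m\to\infty$. Moreover
$$|[E^{k+1}]|+|[y^{k+1}]|\le(\e_3+o(1))|[\mathsf u^k]|,\qquad |[\phi^{k+1}]|\le(C_3+C+o(1))|[\mathsf u^k]| .$$
Choose $\e_3$ small and $C_3$ large, then $m$ large, then $L$ large. We obtain \eqref{cone} at step $k+1$.

Since $E=o(1)$, the values $\mathsf u^{k+1}$ and $\mathsf s^{k+1}$ are themselves given by the diagonal matrix up to $(\e(m)+o(1))m^{-2}$. So $|\mathsf s^{k+1}|\le m^{-2}$, and the range of $\mathsf u^{k+1}$ covers $[-m^{-2},m^{-2}]$. This defines $\mathcal I_{k+1}$. The construction continues as long as $y$ stays in the tube and $\tilde t\le\mu^{-1}\log L$. The type of each pulse can be decided when the pulse starts.

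\smallskip
\emph{Step 2: the effect of one pulse.} A pulse of type $l$ lasts $O(m)$ periods. During this time $(\zeta,J)$ stays within $O(m^{-2})$ of the homoclinic orbit, taken from $z_{-m-l}$ to $z_m$. By \eqref{phidot}, the increments of the $\phi_i$ are those of that orbit up to $O(1/m)$. From $z_{-m-l}$ to $z_0$, the increment on that orbit is a number depending only on $m$, plus $l\vartheta+O(e^{-cm})$.

Since $\zeta$ is integrable along the homoclinic orbit, \eqref{ydot} shows that the pulse changes $y_i$ by
$$\mu\,g_i(y)\Im\big(G_me^{-il\vartheta}e^{-i\phi_i}\big)+O(\mu/m),\qquad |G_m|=|G|\ne0 .$$
Here $y$ and $\phi$ are evaluated at the start of the pulse, and $G_m$ depends only on $m$.

Let $y^\sharp$ be the current target on the segment, and put
$$\Zc=\sum_i(y_i-y_i^\sharp)\,g_i(y)\,e^{-i\phi_i}.$$
The pulse changes $|y-y^\sharp|^2$ by $2\mu\Im(G_me^{-il\vartheta}\Zc)+O(\mu/m)$. Pick one solution in the current interval. By the definition of $l_0$, we can choose $l$ so that this imaginary part is at most $-c|\Zc|$ for that solution. By \eqref{cone}, $\Zc$ varies by only $O(m^{-2})$ on the interval. Hence, for \emph{every} solution that follows the pulse,
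\begin{equation}\label{gain}
|y-y^\sharp|^2\quad\text{changes by at most}\quad\mu\,(-c|\Zc|+C/m).
\end{equation}

\smallskip
\emph{Step 3: $\Zc$ is not small on average.} Consider a window of $n_1=\lceil(\mu\varpi)^{-1/2}\rceil$ consecutive pulses. Since $\mu n_1\to0$, $y$ changes by $o(1)$ in the window. By \eqref{diff}, for $i\ne i'$ the derivative of $\phi_i-\phi_{i'}$ is $\varpi(w+o(1))$, where $w$ is constant in the window and bounded away from $0$. Since $\varpi n_1\to\infty$, the time average of $e^{i(\phi_i-\phi_{i'})}$ is $o(1)$. The time average of $|\Zc|^2$ is therefore
$$\sum_i(y_i-y_i^\sharp)^2g_i(y)^2+o(1).$$
The function $|\Zc|^2$ changes by $o(1)$ during one pulse, the pulses have comparable durations, and $|\Zc|\le C|y-y^\sharp|$. So if $|y-y^\sharp|\ge\e_2/2$, the mean of $|\Zc|$ over the starting points of the pulses is at least $c\,\e_2$.

Take $m$ large compared with $1/\e_2$. By \eqref{gain}, $|y-y^\sharp|^2$ then decreases by at least $c\,\e_2\mu n_1$ over each window that starts with $|y-y^\sharp|\ge\e_2/2$. Over any window it changes by $o(1)$.

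If initially $|y-y^\sharp|\le2\e_2$, this distance thus stays below $3\e_2$, so $y$ stays in the tube. After a fixed multiple of $1/\mu$ pulses it is at most $\e_2$, for all solutions in the current interval. We then pass to the next target. Any point of the last interval gives the required solution.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take $\rho=4K^2(c_dL)^{-2s}$, which satisfies \eqref{rho} for $L$ large. Apply Proposition \ref{steer} to a sequence of targets going from $\one$ to $0$ and back, $q$ times. Put $\psi=\tau(\xi)$.

By \eqref{scales} and Lemma \ref{ext}, the low modes, the part $v$ and the correction $\tau(\xi)-\xi$ all have $H^s$ norm $o(L^s\rho^{1/2})$. Therefore
$$\|\psi\|_{H^s}^2=L^{2s}\sum_cc^{2s}I_c+o(K^2),$$
where the sum runs over the high modes.

When $|y|\le\e_2$ we have $I_{c_d}\ge\rho$, so $\|\psi\|_{H^s}^2\ge(4-o(1))K^2$. When $|y-\one|\le\e_2$, the actions $I_{c_0}$ and $I_{c_{i,m}}$ are at most $8\rho$, and $I_{c_i}\le2\e_1\rho$ for $i\ge1$. By (b) and the choice of $\e_1$,
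$$\|\psi\|_{H^s}^2\le(40\e_0+o(1))K^2<\delta^2 .$$
This proves \eqref{growth}. The inequalities are strict and the flow is continuous on $H^s$, so we may replace the datum by a nearby trigonometric polynomial.

The total time is $O(1/\mu\beta\eta)=O(N^{-1/2}L^4\rho^{-2})$. If $q$ and $K/\delta$ are fixed, then so are the list of modes and all the constants of the construction. For small $\delta$ we may take $Y=\delta^{-2}$ in Lemma \ref{closed}. Then $\rho$ is comparable to $L^{-2s-1}$, so \eqref{rho} holds, and
$$T_{2q}\le CN^{-1/2}\delta^{-8s-12}\le\delta^{-8s-12}.$$
\qed

\section{Generalizations and comments}

\begin{itemize}
\item The solution in Theorem \ref{main} depends on $K$. We do not prove that \eqref{nls} has a single orbit that is unbounded in $H^s$. The construction of \cite{Che26} on the two-dimensional torus uses exact invariant tori of the integrable one-dimensional equation, and these are not available here.

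\item The hypothesis on $a$ enters only through $\sigma_1>0$ and $\sum k^2|a_k|^2>0$. So $a$ may change sign, and it may be arbitrarily close to a constant. In particular, the stability of the integrable equation is destroyed by every nonconstant smooth perturbation of its coefficient.

\item The exchanged actions have size $\rho$. This is much smaller than the mass, and also smaller than the width $\eta$ of the resonance of the engine. For this reason a polynomial time is possible even when the normal form is convex. The threshold on $\delta$ in the time bound depends on $K/\delta$ in a way that we have not made explicit.

\item One may add to $H$ the integral of any real polynomial in $(\psi,\bar\psi)$, with smooth coefficients, that vanishes to order $2r+2$ at the origin. Such a term is absorbed in $R$, so Theorem \ref{main} still holds, for a solution defined on $[0,T_{2q}]$.

\item Proposition \ref{steer} allows any finite itinerary along the segment. The beating of \cite{GV11} is periodic and takes place between two modes of the same size. The same equation thus also has beatings between modes whose sizes have an arbitrarily large ratio, with successive amplitudes chosen freely.
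\end{itemize}

\begin{thebibliography}{CKSTT10}

\bibitem[Arn64]{Arn64} V.~I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. \textbf{5} (1964), 581--585.

\bibitem[BG06]{BG06} D.~Bambusi and B.~Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. \textbf{135} (2006), 507--567.

\bibitem[Bou00]{Bou00} J.~Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal. (2000), Special Volume, Part I, 32--56.

\bibitem[Che26]{Che26} X.~Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem[CKSTT10]{CKSTT10} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010), 39--113.

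\bibitem[GTu17]{GTu17} V.~Gelfreich and D.~Turaev, \emph{Arnold diffusion in a priori chaotic symplectic maps}, Comm. Math. Phys. \textbf{353} (2017), 507--547.

\bibitem[Giu21]{Giu21} F.~Giuliani, \emph{Transfers of energy through fast diffusion channels in some resonant PDEs on the circle}, Discrete Contin. Dyn. Syst. \textbf{41} (2021); arXiv:2009.04228.

\bibitem[GGMP21]{GGMP21} F.~Giuliani, M.~Guardia, P.~Martin and S.~Pasquali, \emph{Chaotic-like transfers of energy in Hamiltonian PDEs}, Comm. Math. Phys. \textbf{384} (2021), 1227--1290.

\bibitem[GPT13]{GPT13} B.~Gr\'ebert, \'E.~Paturel and L.~Thomann, \emph{Beating effects in cubic Schr\"odinger systems and growth of Sobolev norms}, Nonlinearity \textbf{26} (2013), 1361--1376.

\bibitem[GTh12]{GTh12} B.~Gr\'ebert and L.~Thomann, \emph{Resonant dynamics for the quintic nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{29} (2012), 455--477.

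\bibitem[GV11]{GV11} B.~Gr\'ebert and C.~Villegas-Blas, \emph{On the energy exchange between resonant modes in nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011), 127--134.

\bibitem[GK15]{GK15} M.~Guardia and V.~Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. \textbf{17} (2015), 71--149.

\bibitem[HP17]{HP17} E.~Haus and M.~Procesi, \emph{KAM for beating solutions of the quintic NLS}, Comm. Math. Phys. \textbf{354} (2017), 1101--1132.

\bibitem[HM82]{HM82} P.~Holmes and J.~Marsden, \emph{Horseshoes in perturbations of Hamiltonian systems with two degrees of freedom}, Comm. Math. Phys. \textbf{82} (1982), 523--544.

\bibitem[Jar26]{Jar26} V.~Jarn\'\i k, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. \textbf{24} (1926), 500--518.

\bibitem[KH95]{KH95} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

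\bibitem[Moe02]{Moe02} R.~Moeckel, \emph{Generic drift on Cantor sets of annuli}, Celestial mechanics, Contemp. Math. \textbf{292}, Amer. Math. Soc., 2002, 163--171.

\bibitem[PP12]{PP12} M.~Procesi and C.~Procesi, \emph{A normal form for the Schr\"odinger equation with analytic non-linearities}, Comm. Math. Phys. \textbf{312} (2012), 501--557.

\bibitem[Ser08]{Ser08} J.-P. Serre, \emph{Topics in Galois theory}, second edition, A K Peters, 2008.

\end{thebibliography}

\end{document}
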